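\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,geometry,parskip,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^{n-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ho}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fl}{\mathbf{f}}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\rb}{\partial^*}
\newcommand{\Dev}{\operatorname{Dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
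\numberwithin{equation}{section}

\title{Partial regularity in anisotropic Mumford-Shah problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a uniformly elliptic norm on $\R^n$. We prove, in every dimension, that the discontinuity set of a minimizer of $\int\Phi(\na u)+\int_{J_u}F(\nu_u)$ is a $C^{1,\gamma}$ hypersurface outside a closed set of dimension at most $n-1-\eta$, with $\eta>0$. The norm only needs to be $C^{1,1}$. The result covers almost minimizers, all uniformly convex $C^{1,1}$ scalar integrands $\Phi$, and in dimension three all such vectorial integrands. The proof uses neither a monotonicity formula nor the first variation of the discontinuity set.
\end{abstract}

\maketitle

\section{Introduction}

Given a convex function $\Phi$ on $\R^{m\times n}$ and a norm $F$ on $\R^n$, the \textit{anisotropic Mumford-Shah energy} of a map $u$ from an open set $\Omega\subset\R^n$ to $\R^m$ is
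\begin{equation}\label{eqn: energy}
\E(u;\Omega):=\int_\Omega\Phi(\na u)\,dx+\int_{J_u\cap\Omega}F(\nu_u)\,d\Hm .
\end{equation}
Here $J_u$ is the jump set of $u$ and $\nu_u$ is its unit normal. Energies of this kind are used in image segmentation \cite{MS} and in brittle fracture \cite{FM}, where $F$ describes a toughness that depends on the orientation of the crack. Weak minimizers are provided by the compactness theory of Ambrosio \cite{A}.

The choice $m=1$, $\Phi(\xi)=|\xi|^2$, $F(\nu)=|\nu|$ gives the classical Mumford-Shah problem. It is the subject of the books \cite{AFP,D2}, and we review it in Section~\ref{sec: classical}.

The central regularity question concerns the \textit{discontinuity set} $K=K(u)$, which we define as the support in $\Omega$ of the measure $\Hm\llcorner J_u$. We split it as
\[
K=\Reg(u)\cup\Sing(u),
\]
where $\Reg(u)$ consists of the points near which $K$ is a $C^{1,\gamma}$ hypersurface; see Definition~\ref{def: regular}. For the classical problem, $\Hm(\Sing(u))=0$ by \cite{AP,AFP2}, and in fact $\dim_{\mathcal H}\Sing(u)<n-1$ by \cite{R,MSo}.

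Much less is known when $F$ is not a Euclidean norm. Density estimates and uniform rectifiability depend only on rough comparisons, and they hold for wide classes of energies \cite{FF,FMT,BL,LSSV,DS,La}. These properties do not produce a single regular point. The theory of \cite{AP,AFP2} is modeled on Allard's theorem for the area, whose monotonicity formula has no counterpart for general $F$ \cite{Al1}. Anisotropic versions of Allard's theorem \cite{Al2,DRFT} ask for control of the anisotropic mean curvature, which is not available here. To our knowledge, it has been open whether $K$ is $C^1$ almost everywhere when $n\ge3$, even for $\Phi(\xi)=|\xi|^2$ and smooth $F$.

We settle this question and bound the dimension of the singular set. Fix $n\ge2$, $m\ge1$, $p\in(1,\infty)$, constants $\La,M\ge1$, and exponents $\sigma,\alpha\in(0,1)$. Let $\cS$ be the class of norms $F\in C^{1,1}_{\rm loc}(\R^n\setminus\{0\})$ with $\La^{-1}|\nu|\le F(\nu)\le\La|\nu|$ and
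\begin{equation}\label{eqn: ellipticity}
\La^{-1}|e|^2\le|\nu|\,D^2F(\nu)[e,e]\le\La|e|^2\qquad\text{for a.e. $\nu$ and all }e\perp\nu .
\end{equation}
The bulk integrands belong to a class $\cB$ of convex $C^1$ functions with three properties:
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\La^{-1}|\xi|^p\le\Phi(\xi)\le\La|\xi|^p$ for every $\Phi\in\cB$.
\item\label{B2} $\cB$ is closed under locally uniform limits and under $\Phi\mapsto t^{-p}\Phi(t\,\cdot)$, $t>0$.
\item\label{B3} Let $\Phi\in\cB$, and let $H$ be $\R^n$ or a half-space with $0\in\partial H$. If $v\in W^{1,p}(B_1\cap H;\R^m)$ minimizes $\int_{B_1\cap H}\Phi(\na v)$ among maps that agree with it near $\partial B_1$, then
\[
\int_{B_r\cap H}|\na v|^p\le Mr^{n-1+\sigma}\int_{B_1\cap H}|\na v|^p\qquad\text{for }0<r<1.
\]
\end{enumerate}
Constants that depend only on $n,m,p,\La,M,\sigma,\alpha$ are called \textit{universal}.

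\begin{remark}\label{rmk: examples}
Call $\Phi$ \textit{uniformly convex} if $\Phi\in C^{1,1}$, $\Phi\ge\Phi(0)=0$ and $2\La^{-1}\le D^2\Phi\le2\La$. In Appendix~\ref{app} we check that each of the following is an admissible class $\cB$, for suitable $M$ and $\sigma$:
\begin{enumerate}[label=(\alph*)]
\item all uniformly convex integrands, when $m=1$ and $n$ is arbitrary;
\item all uniformly convex integrands, when $n\le3$ and $m$ is arbitrary;
\item all uniformly convex quadratic forms, for any $m$ and $n$;
\item the single integrand $|\xi|^p$, for any $m$, $n$ and $p$.
\end{enumerate}
\end{remark}

We work in the energy space $GSBV^p$, which is recalled in Section~\ref{sec: gsbv}.

\begin{definition}\label{def: almost min}
A map $u\in GSBV^p_{\rm loc}(\Omega;\R^m)$ is an \textit{almost minimizer} with constant $\kappa\ge0$ if for each $x\in\Omega$ there are $\Phi_x\in\cB$ and $F_x\in\cS$ whose energy $\E_x$ satisfies
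\[
\E_x(u;B_r(x))\le\E_x(v;B_r(x))+\kappa r^{n-1+\alpha}\qquad\text{whenever }\{v\ne u\}\Subset B_r(x)\Subset\Omega .
\]
\end{definition}

Local minimizers of \eqref{eqn: energy} have $\kappa=0$. By freezing coefficients, the definition also covers integrands that are H\"older continuous in $x$, and bounded lower order terms. For $m=1$, truncation shows that it covers the usual fidelity term $\int|u-g|^2$ with $g\in L^\infty$.

\begin{theorem}\label{thm: main}
There are universal constants $\gamma,\eta\in(0,1)$ such that every almost minimizer $u$ satisfies $\Hm(K\triangle J_u)=0$, and $K$ is a $C^{1,\gamma}$ hypersurface outside the relatively closed set $\Sing(u)$, with
\[
\dim_{\mathcal H}\Sing(u)\le n-1-\eta .
\]
\end{theorem}

\begin{remark}
Triple junctions show that the singular set can have dimension $n-2$. We do not determine the best $\eta$. For $n\ge3$ this is open even for the classical problem.
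\end{remark}

Behind Theorem~\ref{thm: main} are an $\e$-regularity theorem and a volume estimate, both with universal constants. We write $N_r(A)$ for the open $r$-neighborhood of a set $A$.

\begin{theorem}\label{thm: quantitative}
There are universal $\bar\e,\bar r,\eta,C>0$ such that the following hold for every almost minimizer $u$ in $B_2$ with $\kappa\le\bar\e$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0\in K$, $K\cap B_1\subset\{|x_n|\le\bar\e\}$ and $\int_{B_1}|\na u|^p\le\bar\e$, then $K$ is regular at $0$ at scale $\bar r$.
\item $|N_r(\Sing(u)\cap B_{1/2})|\le Cr^{1+\eta}$ for all $r\in(0,1/4]$.
\end{enumerate}
\end{theorem}

We now describe the proof. Suppose that $u$ is close to two very different constants on the two sides of a hyperplane. Following David \cite{D1}, we take a superlevel set $E$ at an intermediate value. By the coarea formula, the \textit{holes} $\rb E\setminus J_u$ are of lower order at all scales. We then follow one quantity, the \textit{defect} $\D$. It is the sum of the bulk energy, the surface energy of $J_u\setminus\rb E$, and the amount by which $E$ fails to minimize the $F$-perimeter. It does not see the curvature of a minimal boundary, so it may be much smaller than the excess.

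The main point is that $E$ supports a Poincar\'e inequality for $u$ outside a set of volume $\D^{n/(n-1)}$ (Lemma~\ref{lem: poincare}). This is superlinear in $\D$, so the exceptional set can be cut away at negligible cost. The compactness argument of De Giorgi, Carriero and Leaci \cite{DCL} can then be run on both sides of $\rb E$ at once, and it shows that $\D$ decays (Proposition~\ref{prop: decay}). We need no Lipschitz approximation of $K$ and no extension of $u$ across it. This step works for every norm $F$.

Ellipticity enters only when we improve the flatness of $E$. We replace $E$ by a nearby minimizer of a penalized perimeter, to which the regularity theory for anisotropic minimal boundaries applies. This is the selection principle of Cicalese and Leonardi \cite{CL}; De Rosa, Neumayer and Yu \cite{DNY} also use a penalization of this kind in a problem without a monotonicity formula. Finally, we show that every ball centered on $K$ contains a regular piece of $K$ of comparable size. The energy therefore cannot concentrate near $\Sing(u)$, which gives the gain $\eta$ as in \cite{D1,R}. The general plan of reducing the problem to minimal surfaces through a decay estimate goes back to \cite{D1,Le}; see also \cite{FLS}.

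Section~\ref{sec: prelim} collects background. Section~\ref{sec: defect} introduces the defect and proves the Poincar\'e inequality, and Section~\ref{sec: decay} proves the decay estimate. Section~\ref{sec: jump} establishes regularity near a pure jump. The two theorems are proved in Section~\ref{sec: proofs}.

\section{Preliminaries}\label{sec: prelim}

The letters $C$ and $c$ denote positive universal constants. Inclusions between rectifiable sets are understood up to $\Hm$-null sets. We write $x=(x',x_n)$, and $B'_r$ is a ball in $\R^{n-1}$. For a rectifiable set $S$ and a set $E$ of finite perimeter, let
\[
\F(S):=\int_SF(\nu_S)\,d\Hm,\qquad P_F(E;U):=\F(U\cap\rb E).
\]
We use the rules for reduced boundaries of unions and intersections in \cite[Chapter 16]{Ma} without comment.

\subsection{Facts about integrands and scaling}
By convexity, \ref{B1} and \ref{B2}, the class $\cB$ is compact under locally uniform convergence. If $\Phi_j\to\Phi$ in $\cB$, then $D\Phi_j\to D\Phi$ pointwise and $|D\Phi_j(\xi)|\le C|\xi|^{p-1}$. The inequality $\Phi_j(\xi_j)\ge\Phi_j(\xi)+D\Phi_j(\xi)\cdot(\xi_j-\xi)$ therefore gives
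\begin{equation}\label{eqn: lsc}
\int_U\Phi(\xi)\le\liminf_j\int_U\Phi_j(\xi_j)\qquad\text{if }\xi_j\rightharpoonup\xi\text{ in }L^p(U).
\end{equation}
All our energies are comparable, with constant $\La$, to the measure
\[
\mu_u:=|\na u|^p\,dx+\Hm\llcorner J_u .
\]
Given $\Phi$ and $F$, we call $u$ \textit{$\omega$-minimal} in a ball $B$ if $\E(u;B)\le\E(v;B)+\omega$ whenever $\{v\ne u\}\Subset B$. Setting $v=0$ on a slightly smaller ball shows that, if $B$ has radius $r$,
\begin{equation}\label{eqn: upper}
\mu_u(B)\le C(r^{n-1}+\omega).
\end{equation}
Define $u_{x,r}(y):=r^{1/p-1}u(x+ry)$. Replacing each $\Phi$ by $r\Phi(r^{-1/p}\,\cdot)\in\cB$, both terms of the energy are multiplied by $r^{1-n}$. So if $u$ is an almost minimizer with constant $\kappa$, then $u_{x,r}$ is one with constant $\kappa r^\alpha$. In particular $u_{x,r}$ is $\kappa r^\alpha$-minimal in $B_1$ when $B_r(x)\Subset\Omega$.

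\begin{definition}\label{def: regular}
We say that $K$ is \textit{regular at $x\in K$ at scale $s$} if, after a rotation, $K$ coincides in $B_s(x)$ with the graph of a function $g$ on $B'_s(x')$ with $|\na g|\le1$ and $s^\gamma[\na g]_{C^{0,\gamma}}\le1$. The exponent $\gamma$ is fixed in \eqref{eqn: exponents}. The set of points that are regular at some scale is $\Reg(u)$. It is relatively open in $K$, and $\Sing(u):=K\setminus\Reg(u)$.
\end{definition}

\subsection{Functions with jumps}\label{sec: gsbv}
Let $U$ be bounded and open. The space $GSBV^p(U;\R^m)$ consists of the maps whose truncated components lie in $SBV(U)$ and for which $\mu_u(U)<\infty$; see \cite[Section 4.5]{AFP} and \cite[Section 2]{DMFT}. It is a vector space, stable under multiplication by Lipschitz functions and by indicators of sets of finite perimeter. \textit{Truncation at level $L$} replaces each component $u^i$ by $\max\{-L,\min\{u^i,L\}\}$. It does not increase $|\na u|$ or enlarge $J_u$. If $U$ is convex and $\Hm(J_u)=0$, then $u\in W^{1,p}(U)$.

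We need three elementary facts. First, let $w$ be scalar and let $W\subset U\setminus J_w$ be a Borel set. The coarea formula, applied to truncations of $w$, gives
\begin{equation}\label{eqn: coarea}
\int_{t_1}^{t_2}\Hm(W\cap\rb\{w>t\})\,dt=\int_{W\cap\{t_1<w<t_2\}}|\na w| .
\end{equation}
Second, let $U$ be convex and let $a$ be a median of $w$ in $U$. Averaging the relative isoperimetric inequality over the levels in $(a,a+t)$ and $(a-t,a)$, we get
\begin{equation}\label{eqn: median}
|U\cap\{|w-a|>t\}|^{\frac{n-1}n}\le C_U\Big(\frac1t\int_U|\na w|+\Hm(J_w\cap U)\Big).
\end{equation}
Third, let $f\in GSBV^p(B_s;\R^m)$ and $\rho<s$. By Fubini's theorem there is $\varrho\in(\rho,s)$ with
\begin{equation}\label{eqn: slice}
\Hm\big(J_{f\chi_{B_\varrho}}\setminus J_f\big)\le\frac{|B_s\cap\{f\ne0\}|}{s-\rho}.
\end{equation}

We also use Ambrosio's compactness theorem.

\begin{theorem}[{\cite{A}, \cite[Theorem 4.36]{AFP}}]\label{thm: ambrosio}
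Let $u_j\in GSBV^p(U;\R^m)$ satisfy $\sup_j\mu_{u_j}(U)<\infty$, and suppose $\sup_j|\{|u_j|>t\}|\to0$ as $t\to\infty$. Then a subsequence converges a.e.\ to some $v\in GSBV^p(U;\R^m)$. Along it, $\na u_j\rightharpoonup\na v$ in $L^p$, and $\Hm(J_v\cap A)\le\liminf_j\Hm(J_{u_j}\cap A)$ for all open $A\subset U$.
\end{theorem}

\subsection{The classical Mumford-Shah problem}\label{sec: classical}
For the classical energy, De Giorgi, Carriero and Leaci \cite{DCL} proved that $\Hm(K\setminus J_u)=0$. Regularity almost everywhere is due to David \cite{D1} in the plane (see also Bonnet \cite{Bon}), and to Ambrosio, Fusco and Pallara \cite{AP,AFP2} in all dimensions. Their $\e$-regularity criterion is the one in Theorem~\ref{thm: quantitative}(i). Porosity of the singular set was shown by David \cite{D1}, Rigot \cite{R}, and Maddalena and Solimini \cite{MSo}. De Philippis and Figalli \cite{DPF} deduced from it the higher integrability of $\na u$. Recent preprints of Deangelis \cite{Dea} and OpenAI \cite{OAI} describe all interior singularities in the plane. We do not use these results.

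\subsection{Anisotropic minimal boundaries}
The regularity of $F$ is used only through the following known theorem.

\begin{theorem}[{\cite{Bo,SS,DuS,Fi}}]\label{thm: perimeter}
There are $\e_1,\rho_1\in(0,1/4)$, $\gamma_0\in(0,1)$ and $L,C\ge1$, depending only on $n$ and $\La$, with the following property. Let $F\in\cS$, $\lambda\ge0$, and let $G$ satisfy
\[
P_F(G;B_{3/4})\le P_F(G';B_{3/4})+\lambda|G\triangle G'|\qquad\text{whenever }G\triangle G'\Subset B_{3/4}.
\]
Suppose that $h:=\lambda+|B_{3/4}\cap(G\triangle\{x_n<0\})|\le\e_1$. Then $G$ agrees a.e.\ in $B'_{\rho_1}\times(-\rho_1,\rho_1)$ with $\{x_n<g(x')\}$, where $|g|\le\rho_1/2$, $|\na g|\le L$, and
\begin{equation}\label{eqn: linear estimate}
\|g\|_{C^{1,\gamma_0}(B'_{\rho_1/2})}\le Ch .
\end{equation}
\end{theorem}

The graph representation is the $\e$-regularity theorem for almost minimal boundaries. It is in \cite{Bo,SS,DuS} for smoother integrands and in Figalli \cite{Fi} for $C^{1,1}$ integrands. Smallness of $h$ implies smallness of the height and of the excess, by the usual density estimates and compactness; see \cite[Section 2]{DPM}. The linear bound \eqref{eqn: linear estimate} then follows from De Giorgi-Nash theory. Indeed, $f(\xi)=F(-\xi,1)$ is $C^{1,1}$ and uniformly convex on $\{|\xi|\le L\}$, and $|\operatorname{div}Df(\na g)|\le\lambda$ weakly. Since $\|g\|_{L^1}\le h$, local boundedness and the Caccioppoli inequality bound $\na g$ by $Ch$ in $L^2_{\rm loc}$. One then applies \cite[Theorem 8.24]{GT} to difference quotients of $g$.

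We can now fix the exponents
\begin{equation}\label{eqn: exponents}
\beta:=\tfrac12\min\big\{\sigma,\alpha,1-\tfrac1p\big\},\qquad\gamma:=\min\big\{\tfrac{\gamma_0}2,\tfrac\beta{2n}\big\}.
\end{equation}

\section{The defect and a Poincar\'e inequality}\label{sec: defect}

Fix $\Phi\in\cB$ and $F\in\cS$. For a ball $B$, a map $u\in GSBV^p(B;\R^m)$ and a set $E$ of finite perimeter in $B$, define
\begin{align*}
\Dev(E;B)&:=P_F(E;B)-\inf\{P_F(G;B):G\triangle E\Subset B\},\\
\D(B)&:=\int_B\Phi(\na u)+\F(B\cap J_u\setminus\rb E)+\Dev(E;B),\\
\Ho(B)&:=\F(B\cap\rb E\setminus J_u).
\end{align*}
We call $\D$ the \textit{defect} of the pair $(u,E)$, while $\Ho$ measures the holes. These quantities increase with $B$ and scale like the energy. Since $F$ is even, they are unchanged when $E$ is replaced by its complement. They satisfy
\begin{equation}\label{eqn: identity}
\E(u;B)+\Ho(B)=\int_B\Phi(\na u)+\F(B\cap J_u\setminus\rb E)+P_F(E;B).
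\end{equation}
If $E=\R^n$, then $\D(B)=\E(u;B)$ and $\Ho(B)=0$. The \textit{flatness} of $E$ is
\[
\fl(E;B_r(x)):=\min\big\{r^{-n}|B_r(x)\cap(E\triangle H)|:\ H\text{ a half-space with }x\in\partial H\big\}.
\]
No minimality of $u$ is assumed in this section.

\begin{lemma}\label{lem: empty ball}
If $B_\rho(y)\subset B_1$, then
\[
P_F(E;B_{\rho/2}(y))\le\Dev(E;B_1)+\frac{2\La}\rho\min\{|B_\rho(y)\cap E|,|B_\rho(y)\setminus E|\}.
\]
\end{lemma}
\begin{proof}
Compare $E$ with $E\setminus B_s(y)$ and with $E\cup B_s(y)$, and average over $s\in(\rho/2,\rho)$.
\end{proof}

The next lemma is a relative isoperimetric inequality inside $E$, with an error given by the deviation from minimality. Its proof is the classical argument for density estimates.

\begin{lemma}\label{lem: isoperimetric}
There is a universal $c_0>0$ such that the following holds. Let $A\subset E$ have finite perimeter in $B_1$, let $0<r<s\le1$, and suppose $|A\cap B_s|\le c_0(s-r)^n$. Then
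\[
|A\cap B_r|^{\frac{n-1}n}\le Ca,\qquad\text{where }a:=\Hm(B_s\cap\rb A\setminus\rb E)+\Dev(E;B_1).
\]
\end{lemma}
\begin{proof}
For $\rho\in(r,s)$, let $A_\rho=A\cap B_\rho$ and $V(\rho)=|A_\rho|$. Since $A_\rho\subset E$, we have $\rb(E\setminus A_\rho)=\rb E\,\triangle\,\rb A_\rho$. Comparing $E$ with $E\setminus A_\rho$ gives
\[
\F(\rb A_\rho\cap\rb E)\le\F(\rb A_\rho\setminus\rb E)+\Dev(E;B_1).
\]
So for a.e.\ $\rho$ the perimeter of $A_\rho$ is at most $C(V'(\rho)+a)$, and the isoperimetric inequality gives $V^{(n-1)/n}\le C_1(V'+a)$. Suppose $V(r)^{(n-1)/n}>2C_1a$. Then $0<V^{(n-1)/n}\le2C_1V'$ a.e.\ in $(r,s)$, whence $V(s)^{1/n}>(s-r)/(2nC_1)$. This is impossible if $c_0=(2nC_1)^{-n}$.
\end{proof}

For $E=\R^n$, the following is a weak form of the Poincar\'e inequality of \cite{DCL}.

\begin{lemma}\label{lem: poincare}
There are universal $\e_2>0$ and $q>p$ with the following property. Let $H$ be $\R^n$ or a half-space with $0\in\partial H$. Suppose that $|B_1\cap(E\triangle H)|\le\e_2$ and $\D(B_1)\le d$ for some $d\in(0,\e_2]$. Then there is $b\in\R^m$ such that
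\begin{equation}\label{eqn: poincare}
\big|B_{1/2}\cap E\cap\{|u-b|>t\,d^{1/p}\}\big|\le C\big(t^{-q}+d^{\frac n{n-1}}\big)\qquad\text{for all }t>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $q_0=0$ and $q_{k+1}=\frac n{n-1}\big(1+q_k(1-\frac1p)\big)$. As long as $q_k\le p$, the bracket is at least $\max\{1,q_k\}$, so $q_{k+1}\ge q_k+\frac1{n-1}$. Let $N$ be the first index with $q_N>p$, and set
\[
q=q_N,\qquad r_k=\tfrac78-\tfrac{3k}{8N},\qquad c_1=c_0\big(\tfrac3{8N}\big)^n.
\]

\textit{Step 1: A first bound.} Choose a universal $h\le1/8$ such that the convex set $U=\{x\in B_{7/8}:\overline{B_h(x)}\subset H\}$ satisfies $|B_{7/8}\cap H\setminus U|\le c_1/3$. Cover $U$ by boundedly many balls $B_{h/2}(y)$ with $y\in U$. Lemma~\ref{lem: empty ball} gives $P_F(E;U)\le C\e_2$, and so $\Hm(J_u\cap U)\le C\e_2$.

Let $b^i$ be a median of $u^i$ in $U$, and let $w$ be any of the $2m$ functions $\pm d^{-1/p}(u^i-b^i)$. Then $\int_{B_1}|\na w|^p\le\La$. Put
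\[
V_k(t):=|B_{r_k}\cap E\cap\{w>t\}| .
\]
By \eqref{eqn: median}, $|U\cap\{w>T\}|\le C(T^{-1}+\e_2)^{n/(n-1)}$. Choosing $T\ge1$ large and $\e_2$ small, both universal, we obtain $V_0(T)\le c_1$.

\textit{Step 2: Iteration.} Let $t\ge T$ and $k<N$. For a.e.\ $t'\in(t,2t)$, Lemma~\ref{lem: isoperimetric} applies to $A=E\cap\{w>t'\}$ with radii $r_{k+1}<r_k$. The set $\rb A\setminus\rb E$ is contained in $E^{(1)}\cap\rb\{w>t'\}$, where $E^{(1)}$ is the set of density points of $E$. The part of this set lying in $J_u$ is disjoint from $\rb E$, so it has measure at most $\La d$. We average the remaining part over $t'$, using \eqref{eqn: coarea} and H\"older's inequality. This yields
\begin{equation}\label{eqn: recursion}
V_{k+1}(2t)^{\frac{n-1}n}\le C\big(t^{-1}V_k(t)^{1-\frac1p}+d\big).
\end{equation}
We claim that $V_k(t)\le C(t^{-q_k}+d^{n/(n-1)})$ for $t\ge2^kT$ and $k\le N$. This is clear for $k=0$. Assume it for some $k<N$. By Young's inequality,
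\[
t^{-1}V_k(t)^{1-\frac1p}\le C\big(t^{-1-q_k(1-\frac1p)}+t^{-p}+d^{\frac n{n-1}}\big).
\]
Since $q_k\le p$ and $t\ge1$, the second term is at most the first. The third is at most $d$. Now \eqref{eqn: recursion} gives the claim for $k+1$.

As $r_N=1/2$, summing over the choices of $w$ proves \eqref{eqn: poincare} for $t\ge2^NT\sqrt m$. For smaller $t$ it holds after enlarging $C$.
\end{proof}

\section{Decay of the defect}\label{sec: decay}

\subsection{The decay estimate}
We show that the defect decays faster than $r^{n-1}$ as long as $E$ is flat and the holes are negligible.

\begin{proposition}\label{prop: decay}
There is a universal $C_*$ such that for every $\tau\in(0,1/8)$ there is $\e(\tau)\in(0,1)$, depending only on $\tau$ and the universal parameters, with the following property. Let $u$ be $\omega$-minimal in $B_1$. Suppose that either $E=\R^n$ or $\fl(E;B_1)\le\e(\tau)$, and that for some $d>0$,
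\[
\D(B_1)\le d\le\e(\tau),\qquad\Ho(B_1)+\omega\le\e(\tau)\,d .
\]
Then $\D(B_\tau)\le C_*\tau^{n-1+\sigma}d$.
\end{proposition}

\begin{proof}
Fix $\tau$. Consider any sequence $\Phi_j,F_j,u_j,E_j,\omega_j,d_j$ that satisfies the hypotheses with $1/j$ in place of $\e(\tau)$. It suffices to find a subsequence along which
\begin{equation}\label{eqn: goal}
\limsup_j\,d_j^{-1}\D_j(B_\tau)\le C\tau^{n-1+\sigma}
\end{equation}
with a universal $C$. The proposition then follows by contradiction, with $C_*=2C$.

\textit{Step 1: Compactness.} We may assume that either $E_j=\R^n=:H$ for all $j$, or $E_j\to H$ in $L^1(B_1)$ for a half-space $H$ with $0\in\partial H$. Write $E_j^+=E_j$ and $H^+=H$, and let $E_j^-,H^-$ be their complements. If $H=\R^n$, objects with a minus sign are ignored.

Lemma~\ref{lem: poincare}, applied to $E_j^\pm$, gives vectors $b_j^\pm$. Let $b_j$ be the function equal to $b_j^\pm$ on $E_j^\pm$, and define $w_j$ by
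\[
u_j=b_j+d_j^{1/p}w_j .
\]
Let $\bar w_j$ be the truncation of $w_j$ at the level $L_j$ given by $L_j^{-q}=d_j^{n/(n-1)}$. By \eqref{eqn: poincare},
\begin{equation}\label{eqn: tails}
|B_{1/2}\cap\{\bar w_j\ne w_j\}|\le Cd_j^{\frac n{n-1}},\qquad|B_{1/2}\cap\{|\bar w_j|>t\}|\le Ct^{-q}\quad\text{for all }t>0.
\end{equation}
The jump sets of $b_j$, $w_j$ and $\bar w_j$ lie in $S_j:=J_{u_j}\cup\rb E_j$. By Lemma~\ref{lem: empty ball} and $\D_j(B_1)\to0$, the measures $\Hm(S_j\cap B_{1/2})$ are bounded, and $\Hm(S_j\cap U)\to0$ for all $U\Subset B_{1/2}\setminus\partial H$.

Set $\Psi_j(\xi)=d_j^{-1}\Phi_j(d_j^{1/p}\xi)\in\cB$ and $\lambda_j=\Psi_j(\na w_j)\,dx$, so that $\lambda_j(B_1)\le1$. Along a subsequence, $\Psi_j\to\Psi\in\cB$ and $\lambda_j$ converges weakly to a measure $\lambda$. By Theorem~\ref{thm: ambrosio}, we may also assume that $w_j\to v$ a.e.\ and $\na w_j\rightharpoonup\na v$ in $L^p(B_{1/2})$, with $J_v\subset\partial H$. Since $q>p$, \eqref{eqn: tails} shows that $\bar w_j\to v$ in $L^p(B_{1/2})$. In particular $v\in W^{1,p}(B_{1/2}\setminus\partial H)$. By \eqref{eqn: lsc},
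\begin{equation}\label{eqn: lower}
\int_{B_\rho}\Psi(\na v)\le\liminf_j\lambda_j(B_\rho)\le1\qquad\text{for }\rho\le1/2 .
\end{equation}

\textit{Step 2: Competitors.} Let $\rho\in(\tau,1/2)$ satisfy $\lambda(\partial B_\rho)=0$, and let $z\in W^{1,p}(B_{1/2}\setminus\partial H)$ agree with $v$ outside $B_\rho$. We claim that
\begin{equation}\label{eqn: comparison 1}
\limsup_j\lambda_j(B_\rho)\le\int_{B_\rho}\Psi(\na z).
\end{equation}
We also claim that, if $z$ is constant on each of the sets $B_\tau\cap H^\pm$, then
\begin{equation}\label{eqn: comparison 2}
\limsup_j\,d_j^{-1}\D_j(B_\tau)\le\int_{B_\rho}\Psi(\na z).
\end{equation}

Extend $z|_{H^\pm}$ by even reflection to $z^\pm\in W^{1,p}(B_{1/2})$, and let $z_j=z^\pm$ on $E_j^\pm$. Then $J_{z_j}\subset\rb E_j$. By dominated convergence, $z_j\to z$ and $\na z_j\to\na z$ in $L^p$, and $\Psi_j(\na z_j)\to\Psi(\na z)$ in $L^1$. Take $\rho<s<s'<1/2$ and $\varphi\in C_c^\infty(B_{s'};[0,1])$ with $\varphi=1$ on $B_s$. Let $\varrho_j\in(\rho,s)$ be given by \eqref{eqn: slice} for $f=w_j-\bar w_j$. Define
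\[
\tilde w_j=w_j+\varphi\,(z_j-\bar w_j)-(w_j-\bar w_j)\chi_{B_{\varrho_j}},\qquad\tilde u_j=b_j+d_j^{1/p}\tilde w_j .
\]
Then $\{\tilde u_j\ne u_j\}\Subset B_{s'}$, and $\tilde w_j=z_j$ in $B_{\varrho_j}$. By \eqref{eqn: slice} and \eqref{eqn: tails},
\[
\Hm(J_{\tilde u_j}\setminus S_j)\le\frac{C}{s-\rho}\,d_j^{\frac n{n-1}}=o(d_j).
\]
Since $\Ho_j(B_1)=o(d_j)$, we obtain
\begin{align}
\E_j(u_j;B_{s'})&=d_j\lambda_j(B_{s'})+\F_j(S_j\cap B_{s'})+o(d_j),\label{eqn: energy of u}\\
\E_j(\tilde u_j;B_{s'})&\le d_j\int_{B_{s'}}\Psi_j(\na\tilde w_j)+\F_j(S_j\cap B_{s'})+o(d_j).\label{eqn: energy of competitor}
\end{align}
On the annulus $A=B_{s'}\setminus B_\rho$ we have $|\na\tilde w_j|\le C(|\na w_j|+|\na z_j|+|\na\varphi||z_j-\bar w_j|)$. The last term tends to zero in $L^p(A)$, because $z=v$ there. Hence
\[
\limsup_j\int_{B_{s'}}\Psi_j(\na\tilde w_j)\le\int_{B_\rho}\Psi(\na z)+C\lambda(\overline A)+C\int_A|\na v|^p .
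\]
We use the minimality of $u_j$, recalling that $\omega_j=o(d_j)$, and then let $s'\downarrow\rho$. This proves \eqref{eqn: comparison 1}.

Now suppose that $z$ is constant on $B_\tau\cap H^\pm$. Then $\tilde u_j$ takes a constant value $k_j^\pm$ on $B_\tau\cap E_j^\pm$. Choose $G_j$ with $G_j\triangle E_j\Subset B_\tau$ and
\[
P_{F_j}(G_j;B_\tau)\le P_{F_j}(E_j;B_\tau)-\Dev(E_j;B_\tau)+o(d_j);
\]
if $E_j=\R^n$, take $G_j=\R^n$. Redefine $\tilde u_j$ in $B_\tau$ to be $k_j^+$ on $G_j$ and $k_j^-$ elsewhere. The bulk energy is unchanged, as is the jump set outside $B_\tau$. Inside $B_\tau$ the jump set lies in $\rb G_j$. Thus \eqref{eqn: energy of competitor} holds with
\[
\Gamma_j:=\F_j(B_\tau\cap J_{u_j}\setminus\rb E_j)+\Dev(E_j;B_\tau)
\]
subtracted from its right side. The same argument now bounds $\limsup_j(\lambda_j(B_\rho)+\Gamma_j/d_j)$ by $\int_{B_\rho}\Psi(\na z)$. Since $\D_j(B_\tau)=d_j\lambda_j(B_\tau)+\Gamma_j$, this proves \eqref{eqn: comparison 2}.

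\textit{Step 3: Conclusion.} We have $\lambda(\partial B_\rho)=0$ for all but countably many $\rho$. So \eqref{eqn: lower} and \eqref{eqn: comparison 1} show that $v$ minimizes $\int\Psi(\na v)$ on each of $B_{1/2}\cap H^\pm$, with free values on $\partial H$. Property \ref{B3}, applied to $2v(\cdot/2)$, gives
\[
\int_{B_r}|\na v|^p\le Cr^{n-1+\sigma}\qquad\text{for }r<1/2.
\]
Let $a^\pm$ be the mean of $v$ over $B_{2\tau}\cap H^\pm$. Take $\zeta\in C_c^\infty(B_{2\tau};[0,1])$ with $\zeta=1$ on $B_\tau$ and $|\na\zeta|\le2/\tau$, and let $z=v+\zeta(a^\pm-v)$ on $H^\pm$. By Poincar\'e's inequality, $\int_{B_{3\tau}}\Psi(\na z)\le C\int_{B_{3\tau}}|\na v|^p$. Then \eqref{eqn: comparison 2} with a suitable $\rho\in(2\tau,3\tau)$ gives \eqref{eqn: goal}.
\end{proof}

\subsection{Density estimates and limits of the energy}
The case $E=\R^n$ gives the lower density bound of \cite{DCL} in our setting.

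\begin{corollary}\label{cor: density}
There are universal $\kappa_0,\theta\in(0,1)$ such that every almost minimizer satisfies
\begin{equation}\label{eqn: density}
\mu_u(B_r(x))\ge\theta r^{n-1}\qquad\text{if }x\in K,\ B_r(x)\Subset\Omega,\ \kappa r^\alpha\le\kappa_0 .
\end{equation}
Moreover, $\Hm(K\triangle J_u)=0$.
\end{corollary}
\begin{proof}
Fix $\tau$ with $C_*\tau^\sigma\le\tau^\beta$. Let $\e=\e(\tau)$, $\kappa_0=\e^2$ and $\theta=2^{1-n}\e/\La$. Suppose that \eqref{eqn: density} fails. For $y\in B_{r/2}(x)$ and $r_k=\tau^kr/2$, we then have
\[
r_k^{1-n}\E_y(u;B_{r_k}(y))\le\e\tau^{k\beta}
\]
when $k=0$. The bound passes from $k$ to $k+1$ by Proposition~\ref{prop: decay}, applied to $u_{y,r_k}$ with $E=\R^n$ and $d=\e\tau^{k\beta}$. So the rectifiable set $J_u$ has density zero at every point of $B_{r/2}(x)$. It is therefore null in that ball, which contradicts $x\in K$.

By the definition of $K$, $\Hm(J_u\setminus K)=0$. At $\Hm$-a.e.\ point outside $J_u$ we have $\mu_u(B_r(x))=o(r^{n-1})$, by \cite[Theorem 2.56]{AFP}. Hence \eqref{eqn: density} gives $\Hm(K\setminus J_u)=0$.
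\end{proof}

We also need a cruder version of the gluing above, in which errors of size $o(1)$ are allowed.

\begin{lemma}\label{lem: limit energy}
Let $u_j$ be $\omega_j$-minimal in $B_R$ for integrands $(\Phi_j,F_j)\to(\Phi,F)$, with $\omega_j\to0$. Let $H$ be $\R^n$ or a half-space, and let $b_j$ be constant on $H$ and on its complement. Suppose that $u_j-b_j\to v\in W^{1,p}(B_R)$ in measure. If $\rho<R$ and $z\in W^{1,p}(B_R)$ agrees with $v$ outside $B_\rho$, then
\[
\limsup_j\E_j(u_j;B_\rho)\le\int_{B_\rho}\Phi(\na z)+P_F(H;B_\rho).
\]
\end{lemma}
\begin{proof}
By \eqref{eqn: upper}, we may pass to a subsequence that attains the upper limit and along which $\mu_{u_j}$ converges weakly to some $\mu$. The right side is continuous in $\rho$. So, after enlarging $\rho$ slightly, we may assume $\mu(\partial B_\rho)=0$.

Let $w_j=u_j-b_j-v$. Let $\bar w_j$ be its truncation at a level $\delta_j$ that tends to zero so slowly that $|\{\bar w_j\ne w_j\}|\to0$. Choose $\rho<s<s'<R$, $\varphi$ and $\varrho_j$ as in Step 2 above, and set
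\[
\tilde u_j=u_j+(z-v)-\varphi\bar w_j-(w_j-\bar w_j)\chi_{B_{\varrho_j}} .
\]
In $B_\rho$ we have $\tilde u_j=b_j+z$. In $A=B_{s'}\setminus B_\rho$ we have $|\na\tilde u_j|\le C(|\na u_j|+|\na v|+\delta_j|\na\varphi|)$, and $J_{\tilde u_j}$ lies in $J_{u_j}\cup\partial H$ up to a set of measure $o(1)$. Therefore
\[
\limsup_j\E_j(\tilde u_j;A)\le C\Big(\mu(\overline A)+\int_A|\na v|^p+\Hm(A\cap\partial H)\Big),
\]
which tends to zero as $s'\downarrow\rho$. The lemma follows from the minimality of $u_j$.
\end{proof}

\section{Regularity near a pure jump}\label{sec: jump}

In this section $u$ is an almost minimizer in $B_2$. On a ball centered at $x$, the quantities $\D$ and $\Ho$ are computed with the integrands $\Phi_x$ and $F_x$.

\subsection{Improvement of flatness}
We only control the deviation of $E$ from minimality at one scale at a time, so Theorem~\ref{thm: perimeter} does not apply to $E$ itself. We apply it to a penalized minimizer instead.

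\begin{lemma}\label{lem: flatness}
There are universal $\e_3,C_{**}>0$ such that, if $0\in K$, $\kappa\le\kappa_0$, $\fl(E;B_1)\le\e_3$ and $\D(B_1)\le d$ with $d\in(0,\e_3]$, then
\[
\fl(E;B_\tau)\le C_{**}\big(\tau^{\gamma_0}\,\fl(E;B_1)+\tau^{-n}d^{\frac1{2n}}\big)\qquad\text{for }0<\tau\le\rho_1/2 .
\]
\end{lemma}
\begin{proof}
Choose coordinates in which $\{x_n<0\}$ attains $\fl:=\fl(E;B_1)$. By the direct method, there is a set $G$ that minimizes
\[
P_F(G;B_1)+\sqrt d\,|G\triangle E|\qquad\text{among sets with }G\triangle E\subset\overline{B_{3/4}} .
\]
Comparison with $E$ gives $\sqrt d\,|G\triangle E|\le\Dev(E;B_1)\le d$, so $|G\triangle E|\le\sqrt d$. By the triangle inequality, $G$ satisfies the hypotheses of Theorem~\ref{thm: perimeter} with $\lambda=\sqrt d$ and $h\le\fl+2\sqrt d$, provided $\e_3$ is small. Let $g$ be the resulting function.

We claim that $|g(0)|\le Cd^{1/(2n)}$. Assume $g(0)\ne0$ and let $\rho=|g(0)|/(1+L)$. The graph of $g$ misses $B_\rho$, so one of $B_\rho\cap E$ and $B_\rho\setminus E$ has volume at most $\sqrt d$. By \eqref{eqn: density}, \eqref{eqn: identity} and Lemma~\ref{lem: empty ball},
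\[
c\rho^{n-1}\le\E(u;B_{\rho/2})\le d+P_F(E;B_{\rho/2})\le2d+C\sqrt d/\rho .
\]
Thus $\rho^n\le C\sqrt d$, which proves the claim.

Let $H'=\{x_n<\na g(0)\cdot x'\}$. By \eqref{eqn: linear estimate},
\[
|B_\tau\cap(E\triangle H')|\le\sqrt d+C\tau^{n-1}\big(|g(0)|+\tau^{1+\gamma_0}(\fl+2\sqrt d)\big).
\]
Dividing by $\tau^n$ completes the proof.
\end{proof}

\begin{lemma}\label{lem: iteration}
There is a universal $\e_4>0$ such that, if $0\in K$ and
\[
\kappa+\fl(E;B_1)+\D(B_1)+\sup_{0<r\le1}r^{1-n-\beta}\Ho(B_r)\le\e_4,
\]
then $\fl(E;B_r)\le Cr^\gamma$ for all $r\le1$.
\end{lemma}
\begin{proof}
By \eqref{eqn: exponents}, we can fix $\tau\le\rho_1/2$ with $C_*\tau^\sigma\le\tau^\beta$ and $C_{**}\tau^{\gamma_0}\le\tau^\gamma/2$. Let $\e=\min\{\e(\tau),\e_3\}$. Choose $d_0\in(0,\e]$ with $C_{**}\tau^{-n}d_0^{1/(2n)}\le\e\tau^\gamma/2$, and let $\e_4=\min\{\e d_0,\kappa_0\}$. We claim that for all $k\ge0$,
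\[
\tau^{k(1-n)}\D(B_{\tau^k})\le d_0\tau^{k\beta},\qquad\fl(E;B_{\tau^k})\le\e\tau^{k\gamma}.
\]
This holds for $k=0$. Assume it for $k$, rescale $B_{\tau^k}$ to $B_1$, and let $d=d_0\tau^{k\beta}$. The rescaled pair has $\Ho(B_1)+\omega\le\e_4\tau^{k\beta}\le\e d$. So Proposition~\ref{prop: decay} gives the first inequality for $k+1$. Since $d^{1/(2n)}\le d_0^{1/(2n)}\tau^{k\gamma}$, Lemma~\ref{lem: flatness} gives the second. Intermediate radii cost a factor depending only on $\tau$.
\end{proof}

\subsection{Choosing the level set}

\begin{definition}\label{def: pure jump}
An almost minimizer $u$ in $B_2$ is \textit{$\delta$-close to a pure jump} if $\kappa\le\delta$ and the following holds. There are a half-space $H$ with $0\in\partial H$, and a function $b$ equal to a constant $b^+$ on $H$ and to a constant $b^-$ off $H$, such that
\[
|b^+-b^-|\ge1/\delta,\qquad|B_1\cap\{|u-b|>\delta\}|\le\delta .
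\]
\end{definition}

In this situation, with $\delta<1/2$, we set
\[
\ell:=\frac{(u-b^-)\cdot(b^+-b^-)}{|b^+-b^-|^2},\qquad E_t:=\{\ell>t\}.
\]
Let $I$ be the set of $t\in(\frac13,\frac23)$ for which $E_t$ has finite perimeter in $B_1$. It has full measure in that interval. We have
\begin{equation}\label{eqn: level sets}
J_\ell\subset J_u,\qquad|\na\ell|\le\delta|\na u|,\qquad|B_1\cap(E_t\triangle H)|\le\delta\quad\text{for }t\in I.
\end{equation}

\begin{lemma}\label{lem: start}
For every $\e>0$ there is $\delta>0$, depending only on $\e$ and the universal parameters, with the following property. If $u$ is $\delta$-close to a pure jump, $x\in K\cap B_{1/4}$ and $t\in I$, then the pair $(u,E_t)$ satisfies
\[
\fl(E_t;B_{1/4}(x))\le\e,\qquad\D(B_{1/4}(x))\le\e+\Ho(B_{1/2}(x)).
\]
\end{lemma}
\begin{proof}
Suppose this fails for $u_j$, $x_j$ and level sets $E_j$, with $\delta_j\to0$. We may assume that the half-spaces converge to some $H$, that $x_j\to x$, and that the integrands $(\Phi_j,F_j)$ at $x_j$ converge to $(\Phi,F)$.

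If $x\notin\partial H$, apply Lemma~\ref{lem: limit energy} in a small ball of fixed radius around $x_j$, with $\R^n$ in place of $H$ and $v=z=0$. It shows that the energy near $x_j$ tends to zero, contrary to \eqref{eqn: density}. So $x\in\partial H$. Translate $x_j$ to the origin. Then $E_j\to H$ in $L^1(B_{1/2})$, and hence $\fl(E_j;B_{1/4})\to0$. Moreover, Lemma~\ref{lem: limit energy} with $v=z=0$ gives
\[
\limsup_j\E_j(u_j;B_\rho)\le P_F(H;B_\rho)\qquad\text{for }\rho\in(\tfrac14,\tfrac12).
\]
Let $\nu$ be the outer normal of $H$ and $Z_j=DF_j(\nu)$. Then $Z_j\cdot e\le F_j(e)$ for all $e$, with equality for $e=\nu$. Take $\zeta\in C_c^\infty(B_\rho;[0,1])$ with $\zeta=1$ on $B_{1/4}$. For every $G$ with $G\triangle E_j\Subset B_{1/4}$, the divergence theorem gives
\[
P_{F_j}(G;B_\rho)\ge\int_GZ_j\cdot\na\zeta=\int_{E_j}Z_j\cdot\na\zeta=F_j(\nu)\int_{\partial H}\zeta\,d\Hm+o(1)\ge P_F(H;B_{1/4})+o(1),
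\]
uniformly in $G$. By \eqref{eqn: identity}, $\D_j(B_{1/4})\le\E_j(u_j;B_\rho)+\Ho_j(B_\rho)-\inf_GP_{F_j}(G;B_\rho)$, with the infimum over the same sets $G$. Consequently
\[
\limsup_j\big(\D_j(B_{1/4})-\Ho_j(B_{1/2})\big)\le P_F(H;B_\rho\setminus B_{1/4}).
\]
Letting $\rho\downarrow1/4$, we see that both inequalities of the lemma hold for large $j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop: pure jump}
There are universal $\delta_0,s_0>0$ such that, if $u$ is $\delta_0$-close to a pure jump, then $K\cap B_{1/8}\ne\varnothing$, and $K$ is regular at scale $s_0$ at each point of $K\cap B_{1/8}$.
\end{proposition}
\begin{proof}
\textit{Step 1: Good levels.} For $x\in B_{1/4}$ and $t\in I$, let
\[
Q_x(t):=\sum_{k\ge1}2^{k(n-1+\beta)}\,\Hm\big(B_{2^{-k}}(x)\cap\rb E_t\setminus J_u\big).
\]
By \eqref{eqn: upper} and H\"older's inequality, $\int_{B_r(x)}|\na u|\le Cr^{n-1/p}$ for $r\le1/2$. Since $\beta<1-1/p$, \eqref{eqn: coarea} and \eqref{eqn: level sets} give $\int_IQ_x\,dt\le C_1\delta_0$. Hence the set
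\[
T_x:=\{t\in I:Q_x(t)\le9C_1\delta_0\}
\]
has measure at least $2/9$. As $|I|=1/3$, \textit{any two of the sets $T_x$ intersect}. For $t\in T_x$ and $r\le1/2$,
\begin{equation}\label{eqn: holes}
\Hm(B_r(x)\cap\rb E_t\setminus J_u)\le C\delta_0r^{n-1+\beta}.
\end{equation}
If $K\cap B_{1/8}$ were empty, then for $t\in T_0$ the perimeter of $E_t$ in $B_{1/8}$ would be at most $C\delta_0$. For small $\delta_0$, this contradicts \eqref{eqn: level sets} and the relative isoperimetric inequality.

\textit{Step 2: Tangent half-spaces.} Let $x\in K\cap B_{1/4}$ and $t\in T_x$. If $\delta_0$ is small, then Lemma~\ref{lem: start} and \eqref{eqn: holes} allow us to apply Lemma~\ref{lem: iteration} to $u_{x,1/4}$ and $4(E_t-x)$. Thus $\fl(E_t;B_r(x))\le Cr^\gamma$ for $r\le1/4$. The normals of optimal half-spaces at scales $r$ and $r/2$ differ by at most $Cr^\gamma$, so they converge. This gives a half-space $H_x=\{y:(y-x)\cdot\nu_x<0\}$, with $|\nu_x|=1$, such that
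\begin{equation}\label{eqn: tangent}
|B_r(x)\cap(E_t\triangle H_x)|\le Cr^{n+\gamma}\qquad\text{for }r\le1/4.
\end{equation}
The sets $E_t$ are nested, and two nested half-spaces with a common boundary point are equal. So $H_x$ does not depend on $t\in T_x$.

Let $x,y\in K\cap B_{1/4}$ with $0<r=|x-y|\le1/8$. Using \eqref{eqn: tangent} at both points with a level $t\in T_x\cap T_y$, we find $|B_r(y)\cap(H_x\triangle H_y)|\le Cr^{n+\gamma}$. By elementary geometry,
\begin{equation}\label{eqn: two point}
|\nu_x-\nu_y|\le C|x-y|^\gamma,\qquad|(y-x)\cdot\nu_x|\le C|x-y|^{1+\gamma}.
\end{equation}

\textit{Step 3: There are no holes.} Fix a point of $K\cap B_{1/8}$, and choose coordinates in which it is the origin and $\nu_0=e_n$. Let $s_0$ be small and universal. By \eqref{eqn: two point}, $K\cap B_{10s_0}$ is the graph of a $\frac14$-Lipschitz function $g$ over a set $Z\ni0$, and the hyperplanes $\partial H_x$ at its points have slope at most $1$. The set $Z\cap\overline{B'_{5s_0}}$ is closed.

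Suppose there is $a\in B'_{s_0}\setminus Z$. Let $x'$ be a point of $Z$ nearest to $a$, let $x=(x',g(x'))$, and take $t\in T_x$. The open cylinder over $B'_{|a-x'|}(a)$ misses $K\cap B_{10s_0}$ and has $x$ on its boundary. So for all small $r$, the set $B_r(x)\setminus K$ contains a ball of radius $cr$ centered on $\partial H_x$. By \eqref{eqn: tangent} and the relative isoperimetric inequality, the perimeter of $E_t$ in this ball is at least $c\,r^{n-1}$ when $r$ is small. This contradicts \eqref{eqn: holes}.

Hence $B'_{s_0}\subset Z$. By \eqref{eqn: two point}, $g$ is differentiable on $B'_{s_0}$ with $[\na g]_{C^{0,\gamma}}\le C$. Decreasing $s_0$ so that $Cs_0^\gamma\le1$ completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec: proofs}

\subsection{A preparatory lemma}
We first show that pure jumps occur at a definite scale in every ball centered on $K$.

\begin{lemma}\label{lem: good ball}
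There is a universal $\delta_1\in(0,\kappa_0]$ with the following property. If $u$ is an almost minimizer in $B_2$ with $\kappa\le\delta_1$ and $0\in K$, then there is a ball $B_{2r}(y)\subset B_1$ with $r\ge\delta_1$ such that $u_{y,r}$ is $\delta_0$-close to a pure jump.
\end{lemma}
\begin{proof}
Suppose that $u_j$ is a counterexample for $\delta_1=1/j$. Subtracting constants, we may assume that $0$ is a median in $B_1$ of each component of $u_j$. By \eqref{eqn: upper} and Theorem~\ref{thm: ambrosio}, along a subsequence $\mu_{u_j}$ converges weakly in $B_1$ to a finite measure $\mu$, and
\[
\arctan u_j\to a\in SBV(B_1;[-\tfrac\pi2,\tfrac\pi2]^m)\qquad\text{a.e.},
\]
where $\arctan$ acts on each component. We may also assume that the integrands at the origin converge to $(\Phi,F)$.

\textit{Case 1: $\Hm(J_a)=0$.} Let $v=\tan a$, whose components may be infinite. The truncations of $v$ are Lipschitz functions of $a$, so they have no jumps. They are limits of the truncations of $u_j$, so their gradients are bounded in $L^p$ independently of the level, and their components have median $0$. By Poincar\'e's inequality, $v\in W^{1,p}(B_1)$. Thus $u_j\to v$ in measure, and $\na u_j\rightharpoonup\na v$ in $L^p$ by Theorem~\ref{thm: ambrosio}.

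By \eqref{eqn: lsc} and Lemma~\ref{lem: limit energy} with $H=\R^n$, the map $v$ minimizes $\int\Phi(\na v)$ under compactly supported perturbations. Using \eqref{eqn: density}, the same lemma with $z=v$, and \ref{B3}, we get
\[
c\rho^{n-1}\le\limsup_j\E_j(u_j;B_\rho)\le\int_{B_\rho}\Phi(\na v)\le C\rho^{n-1+\sigma}.
\]
This is false for small $\rho$.

\textit{Case 2: $\Hm(J_a)>0$.} Since $J_a$ is rectifiable, it meets some $C^1$ hypersurface $S$ in a set of positive measure. At $\Hm$-a.e.\ $y\in J_a\cap S$, the jump normal of $a$ is normal to $S$, and $\mu(B_r(y)\setminus S)=o(r^{n-1})$ by \cite[Theorem 2.56]{AFP}. Fix such a point. Let $H^\pm$ be the half-spaces through the origin bounded by $T_yS$, and let $a^+\ne a^-$ be the corresponding one-sided limits of $a$ at $y$. Put $U_k=\{x\in\overline{B_1}:\dist(x,T_yS)\ge1/k\}$.

Choose $r_k\to0$ with $r_k^{1-n}\mu(y+r_kU_k)<1/k$. Then choose $j_k\ge1/r_k$ so large that $v_k:=(u_{j_k})_{y,r_k}$ satisfies
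\[
\mu_{v_k}(U_k)<1/k,\qquad\arctan\big(r_k^{1-1/p}v_k\big)\to a^\pm\ \text{ in measure on }B_1\cap H^\pm .
\]
Apply \eqref{eqn: median} on an increasing sequence of convex sets compactly contained in $B_1\cap H^\pm$. This gives vectors $b_k^\pm$ such that $v_k-b_k^\pm\to0$ in measure on $B_1\cap H^\pm$. It follows that $\arctan(r_k^{1-1/p}b_k^\pm)\to a^\pm$. Since $\arctan$ is $1$-Lipschitz,
\[
\liminf_k\,r_k^{1-1/p}|b_k^+-b_k^-|\ge|a^+-a^-|>0 .
\]
So $|b_k^+-b_k^-|\to\infty$, and $v_k$ is $\delta_0$-close to a pure jump for large $k$. As $r_k\ge1/j_k$, this contradicts the choice of $u_{j_k}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm: quantitative}]
\textit{Part (i).} The map $u$ belongs to $W^{1,p}$ on each of the convex sets $D^\pm=B_1\cap\{\pm x_n>\bar\e\}$. Let $b^\pm$ be its means on these sets. For $\bar\e\le1/2$, Poincar\'e's inequality gives
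\begin{equation}\label{eqn: caps}
\int_{D^\pm}|u-b^\pm|^p\le C\bar\e .
\end{equation}
There is a universal $a_0>0$ such that $|b^+-b^-|\ge a_0$ whenever $\bar\e\le a_0$. Otherwise we would find a sequence with $\kappa_j\to0$, $0\in K(u_j)$ and $u_j-b_j^+\to0$ in measure on $B_1$. Lemma~\ref{lem: limit energy} with $H=\R^n$ would then give $\mu_{u_j}(B_{1/2})\to0$ along a subsequence, contrary to \eqref{eqn: density}.

Fix a universal $r\le1$ with $a_0r^{1/p-1}\ge1/\delta_0$. If $\bar\e$ is small enough, then \eqref{eqn: caps} and Chebyshev's inequality show that $u_{0,r}$ is $\delta_0$-close to a pure jump. Proposition~\ref{prop: pure jump} gives (i) with $\bar r=s_0r$.

\textit{Part (ii).} We may assume that $\bar\e\le\delta_1$ and that $\Sigma:=\Sing(u)\cap B_{1/2}$ is nonempty. Let $x\in\Sigma$ and $r\le1/4$. Apply Lemma~\ref{lem: good ball} to $u_{x,r}$, and then Proposition~\ref{prop: pure jump}. For a universal $\vartheta\in(0,1/2)$, this gives a point $y(x)\in K$ with
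\[
B_{2\vartheta r}(y(x))\subset B_r(x)\setminus\Sing(u).
\]
Let $B_r(x_1),\dots,B_r(x_J)$ be a maximal disjoint family with centers in $\Sigma$. The balls $B_{3r}(x_i)$ cover $N_r(\Sigma)$. So by \eqref{eqn: upper} and \eqref{eqn: density}, the function $\phi(r):=\mu_u(N_r(\Sigma))$ satisfies
\begin{equation}\label{eqn: count}
\theta Jr^{n-1}\le\phi(r)\le CJr^{n-1}.
\end{equation}
The balls $B_{\vartheta r}(y(x_i))$ are disjoint and lie in $N_r(\Sigma)\setminus N_{\vartheta r}(\Sigma)$. By \eqref{eqn: density} and \eqref{eqn: count},
\[
\phi(r)-\phi(\vartheta r)\ge\theta J(\vartheta r)^{n-1}\ge c\,\phi(r).
\]
Since $\phi(1/4)\le C$, iteration gives $\phi(r)\le Cr^\eta$ for a universal $\eta\in(0,1)$. Using \eqref{eqn: count} once more, we conclude that $|N_r(\Sigma)|\le CJr^n\le Cr^{1+\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Corollary~\ref{cor: density} gives $\Hm(K\triangle J_u)=0$. By Definition~\ref{def: regular}, $\Sing(u)$ is relatively closed and $\Reg(u)$ is a $C^{1,\gamma}$ hypersurface. Cover $\Omega$ by countably many balls $B_{r/2}(x)$ with $B_{2r}(x)\Subset\Omega$ and $\kappa r^\alpha\le\bar\e$. By Theorem~\ref{thm: quantitative}(ii), applied to $u_{x,r}$, each set $\Sing(u)\cap B_{r/2}(x)$ has upper Minkowski dimension at most $n-1-\eta$. The bound on the Hausdorff dimension follows.
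\end{proof}

\appendix

\section{Admissible bulk integrands}\label{app}

We verify Remark~\ref{rmk: examples}. Properties \ref{B1} and \ref{B2} are immediate, with $p=2$ in cases (a)--(c). All four classes are invariant under rotations of $\R^n$. We prove \ref{B3} for $H=\{x_n>0\}$; the case $H=\R^n$ is the same without the reflection. Write $B_r^+=B_r\cap H$ and $e=\int_{B_1^+}|\na v|^p$. It suffices to consider $r\le1/2$.

\textit{Cases (a) and (b).} Let $w$ be a difference quotient of $v$ in a direction parallel to $\partial H$. Then $\int_{B_{7/8}^+}A\na w\cdot\na\psi=0$ for all $\psi$ that vanish near $\partial B_{7/8}$, where $A$ is measurable and $2\La^{-1}\le A\le2\La$. The even reflection of $w$ solves a system of the same type in $B_{7/8}$. Therefore
\[
\int_{B_r^+}|\na w|^2\le Cr^\lambda e .
\]
Here $\lambda>0$ in general, by hole filling, and $\lambda>n-2$ if $m=1$, by the De Giorgi-Nash theorem. The same bound holds for $\na\na'v$, where $\na'$ is the tangential gradient.

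Let $X$ be the last column of $D\Phi(\na v)$. The tangential derivatives of $D\Phi(\na v)$ are bounded by $C|\na\na'v|$. By the Euler-Lagrange equation, so is $\partial_nX$. Uniform convexity makes $\partial_nv$ a Lipschitz function of $(\na'v,X)$, so $|D^2v|\le C|\na\na'v|$. By Poincar\'e's inequality,
\[
\int_{B_r^+}|\na v-(\na v)_{B_r^+}|^2\le Cr^{\lambda+2}e .
\]
In both cases $\lambda+2>n-1$. Choose $\sigma\in(0,1)$ with $n-1+\sigma\le\lambda+2$. Summing the differences of the means over dyadic radii gives $|(\na v)_{B_r^+}|^2\le Cr^{\sigma-1}e$, and \ref{B3} follows.

\textit{Case (c).} Now $A$ is constant, so tangential derivatives of every order are solutions and satisfy the Caccioppoli inequality. The equation controls the normal derivatives. Sobolev embedding gives $|\na v|^2\le Ce$ on $B_{1/2}^+$.

\textit{Case (d).} The even reflection of $v$ is $p$-harmonic in $B_1$. Hence $|\na v|^p\le Ce$ on $B_{1/2}$, by \cite{U} for $p\ge2$ and \cite{AF} for $p<2$.

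\end{document}
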